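# Calabi–Yau varieties of every finite height

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the Artin–Mazur height in families of Calabi–Yau varieties of dimension $n\ge 3$. By a theorem of van der Geer and Katsura, a finite height is at most $h^{1,n-1}+1$. We prove that in a locally complete family with big monodromy, every value up to this bound occurs in every sufficiently large characteristic. In particular, the finite heights of smooth quintic threefolds in large characteristic are exactly $1,2,\dots,102$.

## 1 Introduction

Let $X$ be a Calabi–Yau variety of dimension $n$ in characteristic $p$. Artin and Mazur [3] attach to $X$ a one-dimensional formal group. Its height $h(X)$, a positive integer or $\infty$, is called the height of $X$. By Yobuko [22] it equals the quasi-$F$-split height.

A basic problem is to decide which heights occur in a given family. For K3 surfaces the finite heights are $1,\dots,10$, and the resulting stratification of the moduli space was described by van der Geer and Katsura [9] and Ogus [18]. In general, van der Geer and Katsura [10] proved that a finite height satisfies

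$$h(X)\le h^{1,n-1}(X)+1. \tag{1}$$

For $n\ge3$, Ogus [19] studied the locus $h(X)\ge2$, and Goto [11] computed heights of Delsarte threefolds. Kawakami, Takamatsu and Yoshikawa [15], [16] gave a formula for the height of a hypersurface. They used it to realise every height in every characteristic, in a dimension depending on the height. As far as we know, it has remained open whether (1) is sharp even for quintic threefolds.

The condition $h(X)>k$ is given by $k$ equations on a moduli space of dimension $h^{1,n-1}$, so varieties of maximal height should be isolated. The moduli space is in general not complete, and all solutions might lie on its boundary or have infinite height. The second possibility does occur for K3 surfaces.

We show that (1) is the only restriction once $p$ is large. Our hypothesis is that the family is *full*: essentially, it is locally complete and has the largest possible monodromy (definition 2.1).

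**Theorem** (4.5). *Let $\mathcal X\to U$ be a full family of Calabi–Yau varieties of dimension $n\ge3$ over $\overline{\mathbb Q}$, and let $W\subsetneq U$ be closed. Modulo every sufficiently large prime, every integer $1\le h\le h^{1,n-1}+1$ is the height of a fibre over $U\setminus W$.*

**Theorem** (4.7). *Let $n\ge3$. For all sufficiently large $p$, the finite heights of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ over $\overline{\mathbb F}_p$ are exactly the integers from $1$ to $\binom{2n+3}{n+1}-(n+2)^2+1$.*

We give no explicit bound for $p$, and we make no claim about infinite height.

In section 3 we lift the height strata to flag spaces that do not depend on $p$, using the flags introduced by Ogus [18]. There the strata are tangent to a foliation, which we control by the Ax–Schanuel theorem [7]. Each stratum is the set of simple zeros of a Hasse invariant on the previous one. We bound the number of unwanted zeros by the method of Stepanov [20], in the spirit of the gcd estimates of Corvaja and Zannier [8]. In section 4 we bound orders of contact, including those at the boundary. That estimate is similar in spirit to those of Binyamini [6] for foliations over number fields.

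## 2 Background and definitions

A Calabi–Yau variety is a connected smooth projective variety $X$ with $\omega_X\cong\mathcal O_X$ and $\mathrm H^i(X,\mathcal O_X)=0$ for $0<i<\dim X$.

Fix $n\ge3$ and a smooth projective family $\mathcal X\to U$ of polarised Calabi–Yau $n$-folds over $\overline{\mathbb Q}\subset\mathbb C$, with $U$ smooth and connected of dimension $d\ge1$. Let $H$ be the primitive de Rham cohomology in degree $n$. It has a connection $\nabla$, a pairing $\langle\cdot,\cdot\rangle$ and a Hodge filtration $F^\bullet$, with graded pieces $\mathrm{gr}^i$. Let $G$ be the symplectic group of a fibre if $n$ is odd, and the special orthogonal group if $n$ is even.

**Definition 2.1.** The family is full if

(i) its Kodaira–Spencer map is an isomorphism, so that $d=h^{1,n-1}$;

(ii) the Zariski closure of its monodromy group on $H$ contains $G$;

(iii) $\operatorname{rank}H\ge 2d+5$ in case $n$ is even.

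We assume throughout that the family is full. We may replace $U$ by any connected variety étale over it. We therefore assume that $U$ is affine with étale coordinates $t_1,\dots,t_d$, that the bundles above are trivialised, and that the monodromy lies in $G$.

Let $\omega$ generate $F^n$. Then $F^1=\omega^\perp$, and by (i) we have an isomorphism

$$\mathrm{gr}^1\to\Omega^1_U,\qquad a\mapsto\langle a,\nabla\omega\rangle. \tag{2}$$

For $E\subseteq F^1$ we write $\bar E$ for its image in $\mathrm{gr}^1$.

### 2.1 Reduction modulo $p$

By a prime we mean a maximal ideal of $\overline{\mathbb Z}$, with residue field $\overline{\mathbb F}_p$. Objects of finite type over $\overline{\mathbb Q}$ can be reduced modulo all primes with $p$ large. We use the same symbols for their reductions.

Modulo $p$, the conjugate filtration begins with $\nabla$-stable subbundles $C_0\subset C_1$. The inverse Cartier operator gives isomorphisms

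$$\varphi_0:\mathrm{Fr}^*\mathrm{gr}^0\to C_0,\qquad \varphi_1:\mathrm{Fr}^*\mathrm{gr}^1\to C_1/C_0, \tag{3}$$

which are horizontal for the canonical connections on their sources [14]. The conjugate filtration is multiplicative. Hence $C_1$ is isotropic because $n\ge3$, and it lies in the primitive part $H$ because $h^{n-2,0}=0$.

**Definition 2.2.** For $A\subseteq\mathrm{gr}^1$, let $\Phi(A)\subseteq C_1$ be the inverse image of $\varphi_1(\mathrm{Fr}^*A)$.

**Lemma 2.3.** *Let $X$ be a fibre over $\overline{\mathbb F}_p$. Put $E_0=0$, and put $E_{i+1}=\Phi(\bar E_i)$ as long as $E_i\subseteq F^1$. If $E_{h-1}\subseteq F^1$ and $E_h\not\subseteq F^1$, then $X$ has height $h$.*

*Proof.* Let $M=\mathrm H^n_{\mathrm{cris}}(X)$, with Frobenius $\varphi$, and let $M^1=\varphi^{-1}(pM)$. For large $p$ the crystalline cohomology is torsion free and the Hodge spectral sequence degenerates. So Mazur's theorem [5, §8] applies: $M^1$ reduces to $F^1$, and $\varphi$ and $\varphi/p$ induce the maps (3).

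Take any $m_0\in M\setminus M^1$. Put $m_1=\varphi m_0$ and $m_{i+1}=\varphi m_i/p$ for $1\le i<h$. By induction, $m_1,\dots,m_i$ lie in $M$ and span $E_i$ modulo $p$. Thus $\varphi^hm_0=p^{h-1}m_h$ with $m_h\in M\setminus M^1$.

The operator $p^{1-h}\varphi^h$ therefore preserves $M\setminus M^1$, a set which generates $M$. So it preserves $M$ and is not nilpotent modulo $p$, and the smallest slope of $M$ is $1-1/h$. By [3], the slopes less than $1$ are those of the formal group. They equal $1-1/h(X)$ if $h(X)$ is finite, and there are none otherwise. □

### 2.2 Generic sequences and degrees

We will work with a sequence of primes with $p\to\infty$ and a non-principal ultrafilter on its index set. The index is suppressed. Assertions about a sequence hold for almost all indices, and implied constants do not depend on the index. The ultraproduct of the residue fields contains $\overline{\mathbb Q}$.

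**Definition 2.4.** Let $T$ be an irreducible variety over $\overline{\mathbb Q}$. A sequence of points or irreducible subvarieties of the reductions of $T$ is generic in $T$ if, for every closed $Z\subsetneq T$ over $\overline{\mathbb Q}$, almost none of its terms is contained in $Z$.

There are only countably many such $Z$. So, by a diagonal argument, a sequence of subsets that is not contained in any $Z$ contains a generic sequence of points.

For a tuple of rational functions on a smooth projective curve $\Gamma$ over $\overline{\mathbb F}_p$, put

$$\delta(a_0:\dots:a_m)=-\sum_{v\in\Gamma}\min_i\operatorname{ord}_v a_i .$$

This is the degree of the corresponding map to $\mathbb P^m$. The degree $\delta(E)$ of a subspace of a trivialised bundle is that of its Plücker vector. Suppose that $\Gamma$ is generic in $T$ and that $y_1,\dots,y_m$ generate $\overline{\mathbb Q}(T)$. Then every fixed rational function on $T$ has degree $O(\delta(1:y_1:\dots:y_m))$ on $\Gamma$.

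### 2.3 The Ax–Schanuel theorem

Let $\mathcal P\to U_{\mathbb C}$ be the $G$-torsor of frames of $H$. It is foliated by the families of parallel frames.

**Theorem 2.5** ([7, Theorem A]). *Let $U'\subseteq U_{\mathbb C}$ be a smooth connected subvariety whose monodromy is Zariski dense in $G$. Let $\mathcal V\subseteq\mathcal P|_{U'}$ be a subvariety of codimension $c$. If a component of the intersection of $\mathcal V$ with a leaf has dimension greater than $\dim U'-c$, then it lies over a subvariety of $U'$ whose monodromy is not Zariski dense in $G$.*

Call a point of $U_{\mathbb C}$ Hodge generic if its Mumford–Tate group contains $G$. Very general points have this property.

**Corollary 2.6.** *Let $U'\subseteq U_{\mathbb C}$ be smooth and connected, and let $\mathcal V\subseteq\mathcal P|_{U'}$ be constructible of codimension at least $c$. At a point lying over a Hodge generic point, the intersection of $\mathcal V$ with a leaf has dimension at most $\max(0,\dim U'-c)$.*

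*Proof.* It suffices to show that an irreducible subvariety of positive dimension through a Hodge generic point has dense monodromy. Its connected algebraic monodromy group is normal in $G$ by [2]. If this group were trivial, the theorem of the fixed part would make the Hodge filtration locally constant, contradicting (2). As $G$ is almost simple, the group equals $G$. □

## 3 The height strata: open part

### 3.1 Flag spaces

For $0\le k\le d$, let $\mathrm{Fl}_k\to U$ be the bundle of isotropic flags $E_1\subset\dots\subset E_k$ in $H$ with $\dim E_i=i$. It is foliated by the families of parallel flags. We write $s=d-k$.

**Definition 3.1.** Let $B_k\subseteq\mathrm{Fl}_k$ be the locus where $E_k\subseteq F^1$ and $\dim\bar E_k=k$. For $k<d$, let $P_k\to B_k$ be the bundle of isotropic lines in $V=E_k^\perp/E_k$. Equivalently, $P_k$ is the inverse image of $B_k$ in $\mathrm{Fl}_{k+1}$.

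Differentiate the equations $\langle E_k,\omega\rangle=0$ along a leaf and use (2). This shows that $B_k$ is smooth of codimension $k$ and transverse to the leaves. So $B_k$ inherits a foliation of rank $s$, whose tangent space is the annihilator of $\bar E_k$. The bundle $V$ has a flat connection along this foliation, which lifts the foliation to $P_k$.

After renumbering, $t_1,\dots,t_s$ are coordinates on the leaves over an open subset of $B_k$. Let $\partial_1,\dots,\partial_s$ be the dual vector fields. They commute, and we call a leaf of $\partial_1,\dots,\partial_r$ an $r$-leaf. On $V$ we have a linear form $f$ and its covariant derivatives:

$$f=\langle\,\cdot\,,\omega\rangle,\qquad \partial_if=\langle\,\cdot\,,\nabla_{\partial_i}\omega\rangle .$$

They define closed subsets of $P_k$ that do not depend on the coordinates:

$$\Theta_k=\{f=0\},\qquad \Sigma_k=\{f=\partial_1f=\dots=\partial_sf=0\}.$$

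**Lemma 3.2.** *The fibres of $\Theta_k$ and $\Sigma_k$ over $B_k$ are integral, of codimension $1$ and $s+1$ in those of $P_k$. Moreover $B_{k+1}=\Theta_k\setminus\Sigma_k$. In particular, all $B_k$ are irreducible and $B_{k+1}\to B_k$ is surjective.*

*Proof.* The vectors $\omega,\nabla_{\partial_i}\omega$ are independent and lie in $F^{n-1}\cap E_k^\perp$. Since $n\ge3$, the space $F^{n-1}$ is isotropic and is contained in $F^2$, which meets $E_k$ trivially. So these vectors span an isotropic subspace of dimension $s+1$ in $V$.

This proves the first claim for odd $n$. For even $n$, note also that the quadratic form on the orthogonal complement of this subspace has rank $\operatorname{rank}H-2d-2\ge3$.

Finally, for $e\in\Theta_k$ the numbers $\partial_if(e)$ are the coordinates of $\bar e$ in $\Omega^1_U/\bar E_k$. This gives the second claim. □

### 3.2 Transcendence of the leaves

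**Proposition 3.3.** *Let $k<d$.*

*(i) No proper closed subvariety of $P_k$ that dominates $B_k$ is invariant under the foliation.*

*(ii) Over a dense open subset of $B_k$, the $s$-leaves meet $\Sigma_k$ in isolated points, and the $1$-leaves meet $\Theta_k$ in isolated points. More precisely, at every point with values in a field extension of $\overline{\mathbb Q}$, the intersection with the formal leaf has finite length.*

*Proof.* A reference flag $E^0_\bullet$ gives smooth surjections from $\mathcal P$ to the flag bundles, which take leaves to leaves.

(i) Let $Z$ be such a subvariety. Along the leaf through a very general point of $B_k$, a parallel frame identifies the fibres of $Z$ with a fixed non-empty proper closed set $Z^0$ of isotropic lines. Put

$$\mathcal V=\{g\in\mathcal P:\ b=gE^0_\bullet\in B_k,\ gZ^0=Z_b\}.$$

The stabiliser of $E^0_\bullet$ is connected and acts transitively on the isotropic lines in $(E_k^0)^\perp/E_k^0$. So the stabiliser of $Z^0$ has positive codimension in it, and $\mathcal V$ has codimension at least $k+1$. But $\mathcal V$ meets a leaf in dimension $d-k\ge1$. This contradicts corollary 2.6.

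(ii) Over Hodge generic points this follows from corollary 2.6. Indeed, $\Sigma_k$ has codimension $d+1$ in $\mathrm{Fl}_{k+1}$. For $\Theta_k$, take for $U'$ a component of a fibre of $(t_2,\dots,t_s)$. It has dimension $k+1$, and $\Theta_k|_{U'}$ has codimension $k+1$.

In either case, let $l_m(z)$ be the length of the intersection at $z$, truncated by the $m$-th power of the maximal ideal. These functions are upper semicontinuous, and the length is infinite exactly when $l_m(z)\ge m$ for all $m$. So the exceptional points form a closed set defined over $\overline{\mathbb Q}$. Its image in the base is closed, and we have seen that it is proper. □

For each $k<d$ we fix an affine open subset $B_k^\circ\subseteq B_k$ over which (ii) holds. We choose it so that it has étale coordinates and the bundles $V$ and $\bar E_i$ are trivialised on it. We also fix generators $y_1,y_2,\dots$ of its coordinate ring, finite in number.

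### 3.3 The strata

Modulo $p$, the space $B_k$ carries the isotropic subbundles $D_{i+1}=\Phi(\bar E_i)$ of $H$, for $0\le i\le k$. By (3) they are parallel in all directions of $B_k$.

**Definition 3.4.** Let $Y_k\subseteq B_k$ be the closed subscheme where $E_i=D_i$ for $1\le i\le k$. On $Y_k$ we put $E_{k+1}=D_{k+1}$. For $k<d$, we also view $Y_k$ as a subscheme of $P_k$, by means of the parallel line $e=E_{k+1}/E_k$.

**Lemma 3.5.** *The scheme $Y_k$ embeds in $U$, is smooth of pure dimension $s$ (or empty), and is tangent to the foliation. For $k<d$ we have*

$$Y_{k+1}=Y_k\cap(\Theta_k\setminus\Sigma_k),$$

*and the points of $Y_k\setminus\Theta_k$ have height $k+1$. A point of $Y_d$ at which $C_1\not\subseteq F^1$ has height $d+1$.*

*Proof.* The formula for $Y_{k+1}$ follows from lemma 3.2. The flag is parallel on $Y_k$, so $Y_k$ is tangent to the foliation.

We have $Y_0=U$. Suppose that $Y_k$ is smooth of dimension $s$. Since $e$ is parallel, the differential of $f(e)$ at a zero is $\sum_i\partial_if(e)\,dt_i$, which is non-zero outside $\Sigma_k$. So $Y_{k+1}$ is smooth of dimension $s-1$.

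The claims about heights follow from lemma 2.3, noting that $E_{d+1}=C_1$ on $Y_d$. □

**Lemma 3.6.** *Let $k<d$. If $Y_k$ contains a sequence of points that is generic in $B_k$, then it contains one that is generic in $P_k$.*

*Proof.* Take the components of $Y_k$ through the given points. The ultraproduct $K^*$ of their function fields carries the derivations $\partial/\partial t_i$, for $i\le s$. The inclusions in $P_k$ give a homomorphism from the coordinate ring of an affine chart of $P_k$ to $K^*$, and it commutes with these derivations. Its kernel defines an invariant subvariety that dominates $B_k$. By proposition 3.3(i) the kernel is zero. So the components are generic in $P_k$, and they contain a generic sequence of points. □

### 3.4 Auxiliary polynomials

Let $k<d$. By a curve in $Y_k$ we mean the smooth projective model $\Gamma$ of an irreducible curve in $Y_k$ that meets $B_k^\circ$. We call $\Gamma$ vertical if $t_2,\dots,t_s$ are constant on it.

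**Definition 3.7.** A point $v\in\Gamma$ is good if all $y_i$ are regular at $v$, and bad otherwise. For good $v$ put $\mu(v)=\min_i\operatorname{ord}_v(y_i-y_i(v))$. For bad $v$ put $\mu(v)=-\min_i\operatorname{ord}_vy_i$. We write

$$\delta_k=\delta(1:y_1:y_2:\dots)=\sum_{v\text{ bad}}\mu(v).$$

Let $e_v$ be a generator of the line $e$ whose coordinates have minimal order $0$ at $v$. If $A$ is a form of degree $N$ on $V$ with $A(e)\ne0$, the product formula gives

$$\sum_v\operatorname{ord}_vA(e_v)=N\delta(e). \tag{4}$$

**Proposition 3.8.** *Let $Z\subset P_k$ be closed and defined over $\overline{\mathbb Q}$. Suppose that either*

*(a) $Z=\Sigma_k$, and $\Gamma$ lies in $\Theta_k$ and is generic in it; or*

*(b) $Z\subsetneq\Theta_k$, and $\Gamma$ is vertical and generic in $P_k$.*

*Then for every $\varepsilon>0$,*

$$\sum_{v\text{ good},\ v\in Z}\mu(v)\le\varepsilon\,\delta(e)+O_\varepsilon(\delta_k).$$

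*Proof.* Put $r=s$ in case (a) and $r=1$ in case (b). Let $K=\overline{\mathbb Q}(B_k)$, let $S$ be the homogeneous coordinate ring of the generic fibre of $P_k$, and let $I\subseteq S$ be the ideal of $Z$. If this fibre has dimension $q$, then $\dim_KS_N$ has order $N^q$, while $\dim_K(S/I)_N=O(N^{q-r-1})$.

Fix a large integer $a$. We look for a non-zero $A\in S_N$ such that

$$\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}A\in I\qquad\text{for }|\alpha|<aN. \tag{5}$$

This is a system of $O_a(N^{q-1})$ linear differential equations for the coefficients of $A$. For large $N$ it has more unknowns than equations. The ring $K\langle\partial_1,\dots,\partial_r\rangle$ is an Ore domain, so the matrix of the system annihilates a non-zero column of differential operators. Applying this column to a suitable monomial in $t_1,\dots,t_r$ gives a non-zero solution $A$.

In case (b), genericity gives $A(e)\ne0$ on $\Gamma$. In case (a) we first remove the factors $f$ from $A$. Here $I$ is prime, so the order of the Taylor expansion $S\to(S/I)[[\tau_1,\dots,\tau_s]]$ is additive on products. The order $c$ of $f$ is finite by proposition 3.3(ii). After division by the largest possible power of $f$, the form $A$ has degree at most $N$ and satisfies (5) with $a-c$ in place of $a$. It is now non-zero on $\Theta_k$, hence on $\Gamma$.

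In both cases we have found $A$ of degree at most $N$, with $A(e)\ne0$, whose derivatives of order less than some $m\ge N/\varepsilon$ lie in $I$. These finitely many relations hold over the complement of a fixed hypersurface in $B_k^\circ$. The good points on that hypersurface have total multiplicity $O_\varepsilon(\delta_k)$.

Let $v$ be any other good point mapping to $Z$. Near its image, $t_1,\dots,t_s$ are étale coordinates on $Y_k$ and $e$ is parallel. Hence all derivatives of the function $A(e)$ with respect to $t_1,\dots,t_r$, of order less than $m$, vanish at that point. Since $p>m$ and the remaining coordinates are constant on $\Gamma$, we get $\operatorname{ord}_vA(e_v)\ge m\,\mu(v)$.

The negative terms in (4) come from poles of the coefficients of $A$, so their sum is $O_\varepsilon(\delta_k)$. The proposition now follows from (4). □

## 4 The height strata: boundary

### 4.1 Extending the Cartier isomorphism

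**Proposition 4.1.** *After replacing $U$ by a variety étale over it, there are a smooth projective compactification $\overline U$ and a filtered vector bundle $H'$ on $\overline U$ with the following properties.*

*(i) $H$ is a subbundle of $H'|_U$ with the induced filtration, and the two have the same $\mathrm{gr}^0$.*

*(ii) The line bundle $\lambda=(\mathrm{gr}^0H')^{-1}$ is big.*

*(iii) Modulo large primes there are subbundles $C_0'\subset C_1'\subset H'$ on $\overline U$, with isomorphisms $\mathrm{Fr}^*\mathrm{gr}^0H'\cong C_0'$ and $\mathrm{Fr}^*\mathrm{gr}^1H'\cong C_1'/C_0'$ that are compatible with (3).*

*Proof.* By [1], after an alteration of the base, a modification of the family extends to a projective toroidal morphism over a smooth $\overline U$, with equidimensional reduced fibres. Let $H'$ be its logarithmic de Rham cohomology in degree $n$. The logarithmic Hodge sheaves are locally free and the Hodge spectral sequence degenerates [12, §7].

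After shrinking $U$, pull-back gives a morphism of variations of mixed Hodge structure $H\to H'|_U$. It is an isomorphism on $\mathrm{gr}^0$, because toroidal singularities are rational. As $H$ is irreducible, (i) follows. The bundle $\lambda$ is the canonical extension of the Hodge line bundle, and it is big because the Kodaira–Spencer map is injective [17].

All this spreads out to large primes. The morphism is log smooth and saturated, hence of Cartier type [21]. So the logarithmic Cartier isomorphism holds [13, Theorem 4.12]. Comparing ranks shows that the conjugate spectral sequence degenerates, which gives (iii). □

We assume that this replacement was made at the outset.

**Corollary 4.2.** *Let $\Gamma$ be a curve that is generic in $U$, and let $A$ be a subspace of $\mathrm{gr}^1$ over its function field. Then*

$$\delta(\Phi(A))=p\,\delta(A)+O(p\,\delta_0),\qquad p\,\delta_0=O(\delta(C_0)). \tag{6}$$

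*Proof.* Up to $O(\delta_0)$, the number $\delta$ attached to a subspace is minus the degree of its saturation in $H'$, or in $\mathrm{gr}^1H'$. By (iii), these saturations satisfy $\deg\Phi(A)=p(\deg A-\lambda\cdot\Gamma)$. This gives the first formula.

For $A=0$ it gives $\delta(C_0)=p\,\lambda\cdot\Gamma+O(\delta_0)$. A multiple of $\lambda$ is the sum of an ample divisor and an effective divisor, and $\Gamma$ is not contained in the latter. Hence $\delta_0=O(\lambda\cdot\Gamma)$, and the second formula follows. □

### 4.2 Orders of contact

For a curve $\Gamma$ in $Y_k$ and any point $v\in\Gamma$, good or bad, put

$$\theta(v)=\operatorname{ord}_vf(e_v),\qquad \sigma(v)=\min\bigl(\theta(v),\operatorname{ord}_v\partial_1f(e_v),\dots,\operatorname{ord}_v\partial_sf(e_v)\bigr).$$

**Proposition 4.3.** *There is a constant $c_1>0$ such that $\sigma(v)\le c_1\mu(v)$ for all $v$, and also $\theta(v)\le c_1\mu(v)$ for all $v$ if $\Gamma$ is vertical.*

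*Proof.* We treat both cases together, with $Z=\Sigma_k$ or $Z=\Theta_k$. If the claim fails, we can choose points $v$ for which $\sigma(v)/\mu(v)$, respectively $\theta(v)/\mu(v)$, tends to infinity. We will construct a non-isolated intersection of $Z$ with a leaf in characteristic zero.

*Step 1: nearby points.* Let $u$ be a uniformiser at $v$, and normalise the absolute value by $|u|^{\mu(v)}=1/2$. Embed $\overline{\mathbb F}_p((u))$ in a complete algebraically closed field $L$ with value group $\mathbb R_{>0}$. The curve gives a point $b\in Y_k(L)$ with $|y_i(b)|\le2$ for all $i$.

For $w\in L$ with $|w|<1$, the isometric substitution $u\mapsto u(1+w)$ gives a second point $b'\in Y_k(L)$. Consider the supremum of $\max_i|y_i(b')-y_i(b)|$ over a closed disc of values of $w$. It is attained, and it depends continuously on the radius. It tends to $0$ with the radius. By the definition of $\mu(v)$, its limit as the radius tends to $1$ is at least $1/2$. So for every fixed $0<\rho<1/2$ we can choose $b'$ at distance exactly $\rho$ from $b$.

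*Step 2: a uniform Taylor estimate.* For $0\le i\le k$, apply (3) to a fixed generator of $\mathrm{gr}^0\otimes\det\bar E_i$ on $B_k^\circ$. This gives a parallel section $Q$ of $\bigwedge^{i+1}H$ on $B_k^\circ$, which is a Plücker vector of $D_{i+1}$.

Consider the $L$-points of $B_k^\circ$ at which all $|y_j|\le2$. There the coordinate norms agree, up to bounded factors, with the norms defined by $H'$ and its graded pieces. For the latter norms the maps (3) are isometries, by proposition 4.1(iii). So there is a constant $c_2$ such that at all these points

$$c_2^{-p}\le|Q|\le c_2^{\,p}. \tag{7}$$

By Hensel's lemma, the étale coordinates of $B_k^\circ$ identify a neighbourhood of $b$ with a polydisc of fixed radius, on which all $|y_j|\le2$. This neighbourhood contains $b'$ if $\rho$ is less than a fixed constant. Write $Q=\sum_\alpha Q_\alpha\tau^\alpha$ on the polydisc.

For $|\alpha|<p$, the equation $\nabla Q=0$ gives $Q_\alpha=M_\alpha(b)Q(b)/\alpha!$. Here the $M_\alpha$ are the iterated connection matrices. They are defined over $\overline{\mathbb Q}$ and grow at most exponentially in $|\alpha|$. For $|\alpha|\ge p$ we use (7) and the Cauchy estimate. In both ranges we obtain

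$$|Q_\alpha|\le c_3^{|\alpha|}\,|Q(b)| \tag{8}$$

with $c_3$ independent of $p$.

*Step 3: passing to the limit.* Let $\mathbb K$ be the ring of bounded sequences of elements of the fields $L$, modulo the sequences tending to zero along the ultrafilter. It is a complete non-archimedean field containing $\overline{\mathbb Q}$.

The points $b,b'$, together with their lines $e$, define points $z,z'\in P_k(\mathbb K)$ over $B_k^\circ$. Their images in $B_k^\circ$ are at distance $\rho$. Both points lie in $Z$, by the choice of $v$ and because the substitution is isometric.

Rescale $Q$ so that $|Q(b)|=1$. For small $\rho$, the estimate (8) lets us pass to the limit term by term in the Taylor series of $Q$. The limit is the series for parallel transport over $\mathbb K$. So the flag $z'$ is the parallel transport of the flag $z$, and $z'$ lies on the analytic $s$-leaf through $z$. If $\Gamma$ is vertical, it lies on the $1$-leaf.

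Since $\rho$ can be arbitrarily small, $z$ is not an isolated point of the intersection of $Z$ with this leaf. This contradicts proposition 3.3(ii). □

### 4.3 Growth of the degrees

The error terms above are all $O(\delta_k)$. We now show that they are negligible compared with $\delta(e)$.

**Proposition 4.4.** *Let $k<d$, and let $\Gamma$ be a curve in $Y_k$ that is generic in $B_k$. Then $p\,\delta_k=O(\delta(e))$.*

*Proof.* Put $\bar\delta=\delta_0+\sum_{i\le k}\delta(\bar E_i)$. We first show that

$$\delta_k=O(\bar\delta). \tag{9}$$

Let $j<k$, and view $\Gamma$ as a curve in $Y_j$, with line $e'=E_{j+1}/E_j$. It lies in $\Theta_j$ and is generic there, by lemma 3.2. We have $\sigma(v)=0$ at good points outside $\Sigma_j$. Propositions 4.3 and 3.8(a), with $\varepsilon=1/(2c_1)$, therefore give

$$\sum_v\sigma(v)\le\tfrac12\delta(e')+O(\delta_j).$$

As $f(e')=0$, it follows that

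$$\delta\bigl(\partial_1f(e'):\dots:\partial_{d-j}f(e')\bigr)=\delta(e')-\sum_v\sigma(v)\ge\tfrac12\delta(e')-O(\delta_j).$$

The point on the left represents the line $\bar E_{j+1}/\bar E_j$ in $\Omega^1_U/\bar E_j$. It is a fixed rational function of the point of $U$ and of $\bar E_j,\bar E_{j+1}$, so its degree is $O(\bar\delta)$. Hence

$$\delta_{j+1}=O(\delta_j+\delta(e'))=O(\delta_j+\bar\delta),$$

and (9) follows by induction on $j$.

Since $E_1=C_0$ and $E_{i+1}=\Phi(\bar E_i)$, the two formulas (6) give

$$p\,\bar\delta=O\Bigl(\sum_{i\le k+1}\delta(E_i)\Bigr)=O(\delta_k+\delta(e)).$$

Together with (9), this gives $p\,\delta_k=O(\delta_k+\delta(e))$. The claim follows because $p\to\infty$. □

### 4.4 Application to heights

**Theorem 4.5.** *Let $\mathcal X\to U$ be a full family of Calabi–Yau varieties of dimension $n\ge3$ over $\overline{\mathbb Q}$, and let $W\subsetneq U$ be closed. Modulo every sufficiently large prime, every integer $1\le h\le h^{1,n-1}+1$ is the height of a fibre over $U\setminus W$.*

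*Proof.* Otherwise there is a sequence of primes with $p\to\infty$ for which the conclusion fails. We work with this sequence as in section 2.2. We prove by induction on $k$ that $Y_k$ contains a sequence of points that is generic in $B_k$. This is clear for $Y_0=U$.

Assume it for some $k<d$. By lemma 3.6 we may take the points to be generic in $P_k$. They then avoid $\Theta_k$ and the inverse image of $W$. By lemma 3.5 they have height $k+1$.

Let $\Gamma$ be the vertical curve through these points. It is generic in $P_k$. The map $(t_1,\dots,t_s)$ is étale on $Y_k\cap B_k^\circ$, so the good points of $\Gamma$ are distinct points of $Y_k$ with $\mu(v)=1$. By (4),

$$\sum_v\theta(v)=\delta(e).$$

By propositions 4.3 and 4.4, the bad points contribute at most $c_1\delta_k=O(\delta(e)/p)$ to this sum. Each good point contributes at most $c_1$. So at least $\delta(e)/(2c_1)$ good points lie in $\Theta_k$.

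Let $Z\subsetneq\Theta_k$ be any closed subset containing $\Sigma_k$. By propositions 3.8(b) and 4.4, at most $\delta(e)/(4c_1)$ of these points lie in $Z$. Lemma 3.5 then gives

$$\#\{v\text{ good}:\ v\in Y_{k+1}\setminus Z\}\ \ge\ \frac{\delta(e)}{4c_1}\ >0. \tag{10}$$

As $Z$ is arbitrary, this completes the induction. Along the way we have found the heights $1,\dots,d$.

For the height $d+1$, take $k=d-1$ and let $Z$ also contain the inverse image of $W$. By lemma 3.5 it suffices to show that $C_1\not\subseteq F^1$ at one of the points counted in (10).

The condition $C_1\subseteq F^1$ is the vanishing of fixed linear forms in the Plücker coordinates of $C_1$. These do not all vanish identically on $\Gamma$, because $f(e)\ne0$. By (6) we have $\delta(C_1)=O(p\,\delta_0)$. So the condition holds at $O(p\,\delta_0)$ good points.

Suppose that $d\ge2$. Then $C_0=E_1$ is part of the flag on $B_{d-1}$, so (6) gives $p\,\delta_0=O(\delta_{d-1})$. By proposition 4.4, $p^2\delta_0=O(\delta(e))$. Thus (10) provides more than enough points.

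Suppose that $d=1$. Then $\Gamma=\overline U$ and $\delta_0=O(1)$, and the count (10) is at least a constant times $p$. The plane $C_1$ is a parallel section of the bundle of isotropic planes in $H$. As in lemma 3.6, the sequence of these sections is generic in an invariant subvariety dominating $U$. This subvariety is the whole bundle, since the monodromy is dense in $G$ and $G$ is transitive on isotropic planes.

The planes contained in $F^1$ form a subvariety of codimension $2$. So the proof of proposition 3.8(b) applies unchanged, with $S$ the Plücker coordinate ring and $\det C_1$ in place of $e$. It shows that $C_1\subseteq F^1$ at no more than $\varepsilon\,\delta(C_1)+O_\varepsilon(1)$ good points, for every $\varepsilon>0$. Since $\delta(C_1)=O(p)$, this is less than (10) for small $\varepsilon$.

So all the heights $1,\dots,d+1$ occur for almost all primes in the sequence, a contradiction. □

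**Remark 4.6.** Some condition on the monodromy is necessary. Let $X$ be the quotient of the product of a K3 surface and an elliptic curve $E$ by the product of an Enriques involution and $-1$. Then $h^{1,2}(X)=11$. However, $\mathrm H^3(X)$ is the tensor product of $\mathrm H^1(E)$ with a self-dual part of rank $12$ of the cohomology of the K3 surface. Its slopes show that a finite height is at most $6$.

### 4.5 Application to hypersurfaces

**Theorem 4.7.** *Let $n\ge3$. For all sufficiently large $p$, the finite heights of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ over $\overline{\mathbb F}_p$ are exactly the integers from $1$ to $\binom{2n+3}{n+1}-(n+2)^2+1$.*

*Proof.* These hypersurfaces have $h^{1,n-1}=\binom{2n+3}{n+1}-(n+2)^2$, so larger finite heights are excluded by (1).

Let $U$ be a slice transverse to the orbits of $\mathrm{PGL}_{n+2}$ in the space of smooth hypersurfaces over $\overline{\mathbb Q}$. Since $n\ge3$, its Kodaira–Spencer map is an isomorphism. Its monodromy group has finite index in that of the universal family, whose Zariski closure contains $G$ by [4]. For even $n$ we have $\operatorname{rank}H-2d-2\ge h^{2,n-2}_{\mathrm{prim}}\ge3$. So the family is full, and theorem 4.5 applies. □

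**Example 4.8.** In every sufficiently large characteristic there are smooth quintic threefolds of each height from $1$ to $102$, and smooth sextic fourfolds of each height from $1$ to $427$.

## References

[1] D. Abramovich and K. Karu, Weak semistable reduction in characteristic 0, *Invent. Math.* 139 (2000).

[2] Y. André, Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part, *Compositio Math.* 82 (1992).

[3] M. Artin and B. Mazur, Formal groups arising from algebraic varieties, *Ann. Sci. École Norm. Sup.* 10 (1977).

[4] A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections complètes, in *Lecture Notes in Math.* 1194, Springer, 1986.

[5] P. Berthelot and A. Ogus, *Notes on crystalline cohomology*, Princeton University Press, 1978.

[6] G. Binyamini, Point counting for foliations over number fields, *Forum Math. Pi* 10 (2022).

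[7] D. Blázquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential approach to Ax–Schanuel, I, arXiv:2102.03384.

[8] P. Corvaja and U. Zannier, Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields, *J. Eur. Math. Soc.* 15 (2013).

[9] G. van der Geer and T. Katsura, On a stratification of the moduli of K3 surfaces, *J. Eur. Math. Soc.* 2 (2000).

[10] G. van der Geer and T. Katsura, On the height of Calabi–Yau varieties in positive characteristic, *Doc. Math.* 8 (2003).

[11] Y. Goto, A note on the formal groups of weighted Delsarte threefolds, *SIGMA* 14 (2018).

[12] L. Illusie, K. Kato and C. Nakayama, Quasi-unipotent logarithmic Riemann–Hilbert correspondences, *J. Math. Sci. Univ. Tokyo* 12 (2005).

[13] K. Kato, Logarithmic structures of Fontaine–Illusie, in *Algebraic analysis, geometry, and number theory*, Johns Hopkins University Press, 1989.

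[14] N. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), *Invent. Math.* 18 (1972).

[15] T. Kawakami, T. Takamatsu and S. Yoshikawa, Fedder type criteria for quasi-$F$-splitting I, arXiv:2204.10076.

[16] T. Kawakami, T. Takamatsu and S. Yoshikawa, Fedder type criteria for quasi-$F$-splitting II, arXiv:2511.17270.

[17] Y. Kawamata, Kodaira dimension of certain algebraic fiber spaces, *J. Fac. Sci. Univ. Tokyo* 30 (1983).

[18] A. Ogus, Singularities of the height strata in the moduli of K3 surfaces, in *Moduli of abelian varieties*, Progr. Math. 195, Birkhäuser, 2001.

[19] A. Ogus, On the Hasse locus of a Calabi–Yau family, *Math. Res. Lett.* 8 (2001).

[20] S. A. Stepanov, On the number of points of a hyperelliptic curve over a finite prime field, *Izv. Akad. Nauk SSSR Ser. Mat.* 33 (1969).

[21] T. Tsuji, Saturated morphisms of logarithmic schemes, *Tunis. J. Math.* 1 (2019).

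[22] F. Yobuko, Quasi-Frobenius splitting and lifting of Calabi–Yau varieties in characteristic $p$, *Math. Z.* 292 (2019).
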